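\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}

\title{Sharp limit formulas and majorization for quantum channels of $SU(1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each component of a tensor product of two holomorphic discrete series of $SU(1,1)$ defines an equivariant quantum channel. Van Haastrecht found the limit of the trace of a $C^1$ function of the output. We extend his formula to compact inputs and to discontinuous or non-Lipschitz functions, including the entropy and all positive powers, under an integrability condition whose endpoint version is false. For the leading component we also prove the majorization conjecture of Lieb and Solovej, and a version of it for inputs with prescribed spectrum.
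\end{abstract}

\section{Introduction}

Wehrl \cite{wehrl} conjectured that coherent states minimize the entropy of the Husimi function, and Lieb \cite{lieb} proved this for the Heisenberg group. The proof for $SU(2)$ by Lieb and Solovej \cite{LSBloch} has two parts: a majorization theorem for a family of quantum channels, and a limit formula which turns traces of functions of the outputs into integrals. They later conjectured the corresponding majorization for $SU(1,1)$ \cite[Conjecture 6.1]{LS11}. Its limiting case, the Wehrl inequality for $SU(1,1)$, was proved by Kulikov \cite{kuli} using the isoperimetric inequality; see also \cite{frank}. The limit formula was studied by van Haastrecht \cite{haas}, who again raised the question of majorization. In this paper we address both parts.

Let $\Hc_\mu$ be the holomorphic discrete series of lowest weight $\mu$, realized on the unit disk $\D$ with invariant measure $\iota$. The projections $P_k$ onto the summands of
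$$\Hc_\mu\otimes\Hc_\nu\cong\bigoplus_{k=0}^\infty\Hc_{\mu+\nu+2k}$$
define the channels
$$\T^\nu_{\mu,k}(A)=P_k(A\otimes I)P_k^*.$$
The main theorem of \cite{haas} states that
\begin{equation}\label{limit}
\lim_{\nu\to\infty}\frac1\nu\Tr\psi(\T^\nu_{\mu,k}(A))=\int_\D\psi(H^k_\mu(A))\,d\iota
\end{equation}
for integer weights, $A\ge0$ of trace one, and $\psi\in C^1([0,1])$ with $\psi(0)=0$. Here $H^k_\mu(A)$ is the generalized Husimi function of Definition \ref{husimi}.

For $SU(2)$ the analogous formula holds for every continuous $\psi$ \cite{ARS,haas2}, and Aschieri, Ruba and Solovej \cite{ARS} gave error bounds. On $\D$ the measure is infinite and the eigenvalues accumulate at $0$, so the behaviour of $\psi$ at $0$ matters. Both \cite{haas} and the Szeg\H{o} theorem for Bergman spaces of Camper and Mitkovski \cite{CM} require $\psi(x)=O(x)$, which excludes the entropy. Our first theorem removes this restriction. Throughout, $\mu>1$ and $\nu\ge1$ are real and $k\ge0$ is an integer.

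\begin{theorem}\label{main}
Let $A\ge0$ be a compact operator on $\Hc_\mu$.
\begin{enumerate}
\item[(a)] Let $\psi\colon[0,\infty)\to\R$ be a locally bounded Borel function, continuous almost everywhere, with $\psi(0)=0$. Put $\Psi(x)=\sup_{[0,x]}|\psi|$. If
\begin{equation}\label{hyp}
\int_\D\Psi(\theta H^k_\mu(A))\,d\iota<\infty\quad\text{for some }\theta>1,
\end{equation}
then $\psi(\T^\nu_{\mu,k}(A))$ is trace-class for large $\nu$ and \eqref{limit} holds.
\item[(b)] If infinite values are allowed, \eqref{limit} holds with no integrability assumption for $\psi(x)=x^p$, $0<p<\infty$. When $\Tr A=1$, the same is true for every continuous convex or concave $\psi$ on $[0,1]$ with $\psi(0)=0$, in particular for $-x\log x$.
\item[(c)] One cannot take $\theta=1$ in \eqref{hyp}. For every $\mu$ there are an $A\ge0$ of trace one and a continuous nondecreasing $\psi$ with $\psi(0)=0$ such that $\int_\D\psi(H^0_\mu(A))\,d\iota<\infty$, while $\Tr\psi(\T^\nu_{\mu,0}(A))=\infty$ for all integers $\nu\ge1$.
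\end{enumerate}
\end{theorem}

Condition \eqref{hyp} is automatic if $A$ is trace-class and $\psi(x)=O(x)$. Thus (a) contains the theorem of \cite{haas}, whose second formula is the case of a Toeplitz input. For $\psi\in C^2$, Proposition \ref{rate} gives an explicit error bound of the optimal order $1/\nu$.

Our second theorem concerns a fixed $\nu$. For a positive compact operator $A$, let $\lambda_0(A)\ge\lambda_1(A)\ge\dots$ be its eigenvalues and put $S_n(A)=\sum_{j<n}\lambda_j(A)$. For $A$ on $\Hc_\mu$, define $A^\downarrow$ by $A^\downarrow z^j=\lambda_j(A)z^j$. A coherent state is the projection onto a reproducing kernel.

\begin{theorem}\label{major}
\leavevmode
\begin{enumerate}
\item[(a)] For every $A\ge0$ of trace one on $\Hc_\mu$ and every $n\ge1$,
$$S_n(\T^\nu_{\mu,0}(A))\le\sum_{j<n}\frac{(\nu)_j}{(\mu+\nu)_j},$$
with equality for coherent states. Hence coherent states minimize $\Tr\psi(\T^\nu_{\mu,0}(A))$ for every continuous concave $\psi$ on $[0,1]$ with $\psi(0)=0$. If $\psi$ is strictly concave and the minimum is finite, they are the only minimizers.
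\item[(b)] If $\nu$ is an integer, then for every compact $A\ge0$ and every $n\ge1$,
$$S_n(\T^\nu_{\mu,0}(A))\le S_n(\T^\nu_{\mu,0}(A^\downarrow)).$$
\end{enumerate}
\end{theorem}

For integer weights, (a) is the conjecture of Lieb and Solovej. The analogues of (b) are due to De Palma, Trevisan and Giovannetti \cite{DTG} for Gaussian channels and to Abreu \cite{abreu2} for $SU(2)$. Combining our two theorems, we find in Corollary \ref{kyfan} that hyperbolic disks maximize every partial sum of eigenvalues of the Toeplitz operator of a set of given measure. For the first eigenvalue this is a theorem of Ramos and Tilli \cite{RT}. For the Fock space it was conjectured by Nicola, Riccardi and Tilli \cite{NRT} and proved in \cite{abreu1}.

We now describe the proofs. A variance estimate gives the limiting distribution of the eigenvalues away from $0$. The main step towards Theorem \ref{main} is then the bound
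$$\#\{j:\lambda_j(\T^\nu_{\mu,k}(A))>\theta s\}\le C\nu\,\iota\{H^k_\mu(A)>s\},$$
which is uniform in $A$, in $s$ and in large $\nu$. For Theorem \ref{major} we raise the weight one unit at a time, as is done in \cite{abreu2}. For $SU(2)$ such a step has two Kraus operators, whereas here it has infinitely many. Its inverse, however, is a difference of two terms. We treat the inverse like an elliptic operator and prove a comparison principle in the spirit of Talenti \cite{talenti}. The test projections come from a degree argument on a Grassmannian.

Section \ref{prelim} fixes notation, and Section \ref{levels} compares the level sets of the different Husimi functions. Section \ref{channels} contains the variance estimate and Section \ref{counting} the uniform bound. Theorems \ref{main} and \ref{major} are proved in Sections \ref{traces} and \ref{majorization}.

\section{Definitions and preliminaries}\label{prelim}

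The facts in this section are standard; see \cite{haas} and the references there. We write $(\nu)_j=\nu(\nu+1)\cdots(\nu+j-1)$ and $d\iota(z)=\pi^{-1}(1-|z|^2)^{-2}dz$, where $dz$ is area measure.

\begin{definition}
For $\nu\ge1$, let $\Hc_\nu$ be the Hilbert space of holomorphic functions on $\D$ with orthonormal basis $e_j(z)=\sqrt{(\nu)_j/j!}\,z^j$, $j\ge0$.
\end{definition}

Its reproducing kernel is $K^\nu_y(x)=(1-x\bar y)^{-\nu}$, and for $\nu>1$ its norm is given by $\nm f^2=(\nu-1)\int_\D|f|^2(1-|z|^2)^\nu d\iota$. We shall use
\begin{equation}\label{beta}
\int_\D|z|^{2j}(1-|z|^2)^\alpha d\iota=\frac{j!}{(\alpha-1)(\alpha)_j},\qquad
\frac{(\alpha+b)_j}{(\alpha)_j}\le(1+j)^b
\end{equation}
for $\alpha>1$ and $b\ge1$. The inequality follows from $1+\frac b{\alpha+i}\le(1+\frac1{1+i})^b$.

The universal cover of $SU(1,1)$ acts unitarily on $\Hc_\nu$ by $gf=((g^{-1})')^{\nu/2}f\circ g^{-1}$. Let $g_z$ be the transvection taking $0$ to $z$, so that
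$$(g_ze_j)(x)=(1-|z|^2)^{\nu/2}K_z^\nu(x)\,e_j\Big(\frac{x-z}{1-x\bar z}\Big).$$
The map $z\mapsto g_ze_j$ is real-analytic and tends weakly to $0$ as $|z|\to1$. Moreover,
\begin{equation}\label{coef}
|\langle g_ze_0,e_j\rangle|^2=|\langle g_ze_j,e_0\rangle|^2=\frac{(\nu)_j}{j!}|z|^{2j}(1-|z|^2)^\nu.
\end{equation}
For $\nu>1$, the Schur orthogonality relations give
\begin{equation}\label{schur}
(\nu-1)\int_\D|\langle f,g_ze_j\rangle|^2d\iota(z)=\nm f^2.
\end{equation}

\begin{definition}\label{husimi}
The generalized Husimi functions of $A\in B(\Hc_\nu)$ are
$$H^j_\nu(A)(z)=\langle Ag_ze_j,g_ze_j\rangle,\qquad j\ge0.$$
\end{definition}

They are real-analytic, bounded by $\nm A$, and equivariant: $H^j_\nu(gAg^{-1})=H^j_\nu(A)\circ g^{-1}$. If $A$ is compact, they tend to $0$ at $\partial\D$. If $\nu>1$ and $A$ is positive or trace-class, then \eqref{schur} gives
\begin{equation}\label{trace}
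(\nu-1)\int_\D H^j_\nu(A)\,d\iota=\Tr A.
\end{equation}

We let $d$ be the hyperbolic distance of curvature $-1$, and $D_z$ the hyperbolic disk of radius $1$ about $z$. Then
\begin{equation}\label{dist}
(1-|z|^2)^{-1}\le e^{d(0,z)}\le4(1-|z|^2)^{-1}.
\end{equation}
The Laplace--Beltrami operator is $\Delta=(1-|z|^2)^2\partial\bar\partial$. The spectrum of $-\Delta$ starts at $1/4$ \cite{mckean}, that is,
\begin{equation}\label{gap}
\frac14\int_\D f^2d\iota\le\int_\D|\nabla f|^2d\iota
\end{equation}
for real compactly supported Lipschitz $f$, where $\nabla$ is the hyperbolic gradient.

Finally, $N(t,A)$ is the number of eigenvalues of $A$ larger than $t$. We use Weyl's inequality $N(s+t,A+B)\le N(s,A)+N(t,B)$, and Ky Fan's principle that $S_n(A)$ is the maximum of $\Tr(QA)$ over orthogonal projections $Q$ of rank $n$.

\section{Level sets of generalized Husimi functions}\label{levels}

Fix a compact $A\ge0$ on $\Hc_\mu$ and write
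$$H^j=H^j_\mu(A),\qquad u=H^0,\qquad m_j(t)=\iota\{H^j>t\}.$$
The numbers $m_j(t)$ are finite for $t>0$. In this section all constants depend only on $\mu$ and $k$. Put $\delta=1/(8\mu)$ and $a=2/\delta$, and define
$$M(z)=\sup_{w\in\D}e^{-ad(z,w)}u(w),\qquad \Lambda f(z)=\int_\D e^{-2d(z,w)}f(w)\,d\iota(w).$$
Thus $M$ is a maximal function of Peetre type \cite{peetre}, and $M(w)\le e^{ad(z,w)}M(z)$. By \eqref{dist}, $\Lambda$ is bounded on $L^1(\iota)$ and on $L^\infty(\iota)$. We show that $M$ controls every $H^j$, and that $H^k$ alone controls the level sets of $M$.

\begin{lemma}\label{pointwise}
For all $j\ge0$ and $z\in\D$,
$$H^j(z)\le C(1+j)^{a+2}M(z),\qquad u(z)\le C\int_{D_z}H^kd\iota,\qquad M(z)^\delta\le C\Lambda(u^\delta)(z).$$
\end{lemma}

\begin{proof}
By equivariance it suffices to prove the first two bounds at $z=0$. Polar coordinates, \eqref{coef} and \eqref{beta} give
$$\int_\D u(w)(1-|w|^2)^{a+2}d\iota(w)=\sum_{j\ge0}\frac{(\mu)_j\,H^j(0)}{(\mu+a+1)(\mu+a+2)_j}.$$
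The left side is at most $4^aM(0)$ by \eqref{dist}. The first bound now follows from \eqref{beta}.

The positive operator $Z=\int_{D_0}(g_we_k)\otimes(g_we_k)^*d\iota(w)$ commutes with rotations, so it is diagonal. By \eqref{coef}, $\langle Ze_0,e_0\rangle>0$. The second bound follows from $\int_{D_0}H^kd\iota=\Tr(AZ)\ge\langle Ze_0,e_0\rangle u(0)$.

For the third, write
\begin{equation}\label{logsub}
u(w)=(1-|w|^2)^\mu\nm{A^{1/2}K^\mu_w}^2.
\end{equation}
The vector $A^{1/2}K^\mu_w$ is antiholomorphic in $w$, so the logarithm and all positive powers of its norm are subharmonic. This gives $u(w)^\delta\le C\int_{D_w}u^\delta d\iota$ at $w=0$, and hence at every $w$. Multiply by $e^{-2d(z,w)}$ and take the supremum over $w$.
\end{proof}

The next lemma rests on the inequality $\Delta\log u\ge-\mu$, which is also the starting point of \cite{kuli}.

\begin{lemma}\label{reverse}
For every $t>0$ we have $\int_{\{u>t\}}u^\delta d\iota\le2t^\delta m_0(t)$.
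\end{lemma}

\begin{proof}
Where $u>0$, \eqref{logsub} gives $\Delta\log u\ge-\mu$, and so $\Delta u^\delta\ge-\delta\mu u^\delta=-u^\delta/8$. The function $f=(u^\delta-t^\delta)_+$ is Lipschitz, with compact support in $\{u>0\}$. By \eqref{gap},
$$\frac14\int f^2d\iota\le\int|\nabla f|^2d\iota=-\int f\,\Delta u^\delta\,d\iota\le\frac18\int f(f+t^\delta)\,d\iota.$$
Hence $\int f^2d\iota\le t^\delta\int f\,d\iota$. Since $(\int f\,d\iota)^2\le m_0(t)\int f^2d\iota$, we get $\int f\,d\iota\le t^\delta m_0(t)$, which is the claim.
\end{proof}

\begin{proposition}\label{maximal}
There are constants $C$ and $L$ such that for all $s>0$
$$\int_{\{M>Ls\}}M^\delta d\iota\le Cs^\delta m_k(s).$$
\end{proposition}

\begin{proof}
By Lemma \ref{pointwise}, $M^\delta\le C_0t^\delta+C_0\Lambda(u^\delta\one_{\{u>t\}})$ for every $t>0$. Let $L_0=(2C_0)^{1/\delta}$. On $\{M>L_0t\}$ the first term is at most $M^\delta/2$, so Lemma \ref{reverse} gives
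\begin{equation}\label{max0}
\int_{\{M>L_0t\}}M^\delta d\iota\le Ct^\delta m_0(t).
\end{equation}
By Chebyshev's inequality there is a constant $L_1$ with $\iota\{M>L_1t\}\le m_0(t)/2$. Thus $E=\{u>t,\ M\le L_1t\}$ has measure at least $m_0(t)/2$.

Let $z\in E$. By Lemma \ref{pointwise}, $H^k\le Ct$ on $D_z$ and $\int_{D_z}H^kd\iota\ge t/C$. For any $\eta>0$ it follows that
$$1/C\le\eta\,\iota(D_0)+C\,\iota(D_z\cap\{H^k>\eta t\}).$$
For a small constant $\eta$ we therefore have $\iota(D_z\cap\{H^k>\eta t\})\ge\eta$. Integrating over $z\in E$ gives
$$\tfrac12\eta\,m_0(t)\le\iota(D_0)\,m_k(\eta t).$$
Insert this in \eqref{max0}, and put $s=\eta t$ and $L=L_0/\eta$.
\end{proof}

\section{Quantum channels}\label{channels}

From now on $\kappa=\mu+\nu+2k$. The function $(z-w)^k$ is a lowest weight vector of weight $\kappa$ in $\Hc_\mu\otimes\Hc_\nu$, and it generates a copy of $\Hc_\kappa$ \cite{pezh,repka}.

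\begin{definition}
Let $P_k^*\colon\Hc_\kappa\to\Hc_\mu\otimes\Hc_\nu$ be the intertwining isometry which sends $e_0$ to a positive multiple of $(z-w)^k$. For $A\in B(\Hc_\mu)$, put $\T^\nu_{\mu,k}(A)=P_k(A\otimes I)P_k^*$.
\end{definition}

This map is completely positive, unital and equivariant. We need only a few of the Clebsch--Gordan coefficients. Put
$$p_r=\frac{(\nu)_k}{(\mu+\nu+k-1)_k}\cdot\frac{(k+1)_r(\mu+k)_r}{r!\,(\kappa)_r},\qquad q=\frac{(k+1)(\mu+k)}\nu.$$

\begin{lemma}\label{CG}
There are $w_j\ge0$ with $\sum_jw_j=1$ and $w_k=p_0$ such that
$$P_k^*e_0=\sum_{j=0}^k(-1)^{k-j}\sqrt{w_j}\,e_j\otimes e_{k-j}.$$
We have $P_k(e_{k+r}\otimes e_0)=\sqrt{p_r}\,e_r$ for $r\ge0$, and $P_k(e_j\otimes e_0)=0$ for $j<k$. Moreover $1-p_0\le q$, $p_r\le q$ for $r\ge1$, and for every $b\geq 0$
\begin{equation}\label{moments}
\lim_{\nu\to\infty}\sum_{r\ge1}(1+r)^b\sqrt{p_r}=0.
\end{equation}
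\end{lemma}

\begin{proof}
By the Chu--Vandermonde identity,
$$\nm{(z-w)^k}^2=\sum_{j=0}^k\binom kj\frac{k!}{(\mu)_j(\nu)_{k-j}}=\frac{k!\,(\mu+\nu+k-1)_k}{(\mu)_k(\nu)_k}.$$
The term $j=k$ equals $k!/(\mu)_k$, so $w_k=p_0$. The raising operator $J=z^2\partial+\nu z$ on $\Hc_\nu$ satisfies $Je_j=\sqrt{(j+1)(\nu+j)}\,e_{j+1}$. Hence
$$P_k^*e_r=(r!(\kappa)_r)^{-1/2}(J\otimes I+I\otimes J)^rP_k^*e_0.$$
The component of this vector in $\Hc_\mu\otimes e_0$ is $\sqrt{p_r}\,e_{k+r}\otimes e_0$. This gives the formulas for $P_k$, and shows that $p_r\le1$.

Next, $p_0$ is a product of $k$ factors in $[0,1]$, each at least $1-(\mu+k-1)/\nu$. Thus $1-p_0\le q$. To prove $p_r\le q$ we may assume $q<1$. A computation shows that $p_{r+1}\le p_r$ exactly when $(r+1)\nu\ge k(\mu+k-1)$, which then holds for all $r$. So $p_r\le p_1\le q$ for $r\ge1$.

Finally, $p_r$ is at most the second fraction in its definition. For fixed $r\ge1$ that fraction decreases to $0$ as $\nu\to\infty$, and for fixed $\nu$ it is $O(r^{-\nu})$. Dominated convergence gives \eqref{moments}.
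\end{proof}

Let $B=\T^\nu_{\mu,k}(A)$. The lemma and equivariance give
\begin{equation}\label{symbol}
H^0_\kappa(B)=\sum_{j=0}^kw_jH^j_\mu(A).
\end{equation}
By \eqref{trace} we recover the identity $\Tr B=\frac{\kappa-1}{\mu-1}\Tr A$ of \cite{haas}. Since also $\nm B\le\nm A$, compact inputs have compact outputs.

We now prove the counterpart of the $C^2$ error bound obtained for $SU(2)$ in \cite{ARS}.

\begin{proposition}\label{rate}
Let $A\ge0$ be trace-class and let $\psi\in C^2([0,\nm A])$ with $\psi(0)=0$. Then
$$\Big|\frac{\Tr\psi(\T^\nu_{\mu,k}(A))}{\kappa-1}-\int_\D\psi(H^k_\mu(A))\,d\iota\Big|\le\frac{5(k+1)(\mu+k)}{(\mu-1)\,\nu}\,\nm{\psi''}_\infty\Tr A^2.$$
\end{proposition}

\begin{proof}
The left side vanishes for linear $\psi$. We may therefore assume $\psi'(0)=0$ and $\nm{\psi''}_\infty=1$, so that $|\psi'(x)|\le x$. Write $H=H^k$. Expand $\psi$ to first order at $H(z)$, and integrate against the spectral measure of $B$ in the unit vector $g_ze_0$. This gives
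\begin{equation}\label{taylor}
|H^0_\kappa(\psi(B))-\psi(H)|\le H\,|H^0_\kappa(B)-H|+\tfrac12v,
\end{equation}
where $v(z)=\nm{(B-H(z))g_ze_0}^2$.

Let $\gamma=\Tr A^2/(\mu-1)$. For every $j$ we have $\int(H^j)^2d\iota\le\int H^j_\mu(A^2)\,d\iota=\gamma$. By \eqref{symbol}, the first term on the right of \eqref{taylor} has integral at most $2(1-p_0)\gamma\le2q\gamma$.

To bound $v(0)$, put $A'=A-H(0)$. Then
$$(B-H(0))e_0=\sqrt{p_0}\,P_k(A'e_k\otimes e_0)+P_k\sum_{j<k}(-1)^{k-j}\sqrt{w_j}\,A'e_j\otimes e_{k-j}.$$
The vector $A'e_k$ is the component of $Ae_k$ orthogonal to $e_k$. By Lemma \ref{CG}, the first summand therefore has squared norm at most $q\nm{Ae_k}^2$. Since $A\ge0$, we also have $\nm{A'e_j}^2\le\nm{Ae_j}^2+H(0)^2$. By equivariance,
$$v\le2qH^k_\mu(A^2)+2\sum_{j<k}w_j\big(H^j_\mu(A^2)+H^2\big)$$
on all of $\D$, so $\int v\,d\iota\le6q\gamma$. Integrating \eqref{taylor} and using \eqref{trace}, we obtain the bound $5q\gamma$.
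\end{proof}

\begin{remark}
The order $1/\nu$ is optimal. For $k=0$, $\psi(x)=x^2$ and $A=e_0\otimes e_0^*$, the error equals
$$\int_\D v\,d\iota\ge p_1\int_\D|\langle Ag_ze_0,g_ze_1\rangle|^2d\iota(z)=\frac{\mu}{2(2\mu-1)(\mu+\nu)}.$$
\end{remark}

\begin{corollary}\label{weyl}
Let $A\ge0$ be compact and nonzero. Then the image of $\iota$ under $H^k_\mu(A)$ is absolutely continuous, and for every $t>0$
$$\lim_{\nu\to\infty}\frac1\nu N(t,\T^\nu_{\mu,k}(A))=m_k(t).$$
\end{corollary}

\begin{proof}
The function $H^k$ tends to $0$ at $\partial\D$, and it is nonzero by \eqref{trace}. Being real-analytic and nonconstant, it has nonzero gradient almost everywhere. This gives absolute continuity, and in particular $m_k$ is continuous on $(0,\infty)$.

For trace-class $A$, the limit follows from Proposition \ref{rate} by squeezing $\one_{(t,\infty)}$ between smooth functions vanishing near $0$. In general, let $0<\epsilon<t$ and choose a nonzero $A_\epsilon\ge0$ of finite rank with $A_\epsilon\le A\le A_\epsilon+\epsilon I$. The maps $\T^\nu_{\mu,k}$ and $H^k_\mu$ are positive and unital. Hence the lower and upper limits for $A$ lie between $m_k(t+\epsilon)$ and $m_k(t-\epsilon)$. Let $\epsilon\to0$.
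\end{proof}

\section{Counting eigenvalues}\label{counting}

Corollary \ref{weyl} gives no control as $t\to0$. This section supplies it.

\begin{proposition}\label{uniform}
For every $\theta>1$ there are $C$ and $\nu_0$, depending only on $\mu$, $k$ and $\theta$, such that
$$N(\theta s,\T^\nu_{\mu,k}(A))\le C\nu\,m_k(s)$$
for all compact $A\ge0$, all $s>0$ and all $\nu\ge\nu_0$.
\end{proposition}

We first dominate the output by an operator of Toeplitz type. Let $\sigma=\sum_{r\ge0}\sqrt{p_r}$, which tends to $1$ as $\nu\to\infty$ by Lemma \ref{CG}. For large $\nu$ and bounded measurable $f\ge0$, define a positive operator on $\Hc_\kappa$ by
$$\langle\Op(f)h,h\rangle=\frac{\kappa-1}\sigma\sum_{r\ge0}\sqrt{p_r}\int_\D f(w)\,|\langle h,g_we_r\rangle|^2d\iota(w).$$
The map $\Op$ is equivariant. We have $\Op(1)=I$ by \eqref{schur}, and $\Tr\Op(f)=(\kappa-1)\int f\,d\iota$.

\begin{lemma}\label{domination}
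There are numbers $\epsilon_\nu\to0$, independent of $A$, such that for large $\nu$
$$\T^\nu_{\mu,k}(A)\le\Op(H^k+\epsilon_\nu M).$$
\end{lemma}

\begin{proof}
Let $h\in\Hc_\kappa$. By Lemma \ref{CG} and equivariance, pairing $P_k^*h$ with $g_ze_0$ in the second factor gives
$$h_z=\sum_{r\ge0}\sqrt{p_r}\,\langle h,g_ze_r\rangle\,g_ze_{k+r}\in\Hc_\mu.$$
We apply \eqref{schur} in the second factor, and then the triangle and Cauchy--Schwarz inequalities:
\begin{align*}
\langle\T^\nu_{\mu,k}(A)h,h\rangle&=(\nu-1)\int_\D\nm{A^{1/2}h_z}^2d\iota(z)\\
&\le(\kappa-1)\int_\D\Big(\sum_r\sqrt{p_r}\,H^{k+r}(z)\Big)\Big(\sum_r\sqrt{p_r}\,|\langle h,g_ze_r\rangle|^2\Big)d\iota(z).
\end{align*}
Thus $\T^\nu_{\mu,k}(A)\le\Op(\sigma\sum_r\sqrt{p_r}H^{k+r})$. Now use the first bound of Lemma \ref{pointwise}, together with \eqref{moments} and $\sigma\sqrt{p_0}\to1$.
\end{proof}

\begin{lemma}\label{schatten}
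There is a constant $C=C(\mu,k)$ such that for large $\nu$ and all bounded measurable $f\ge0$
$$\Tr\big(\Op(f)^\delta\big)\le C\nu\int_\D\sup_{w\in\D}\big(e^{-2d(z,w)}f(w)^\delta\big)\,d\iota(z).$$
\end{lemma}

\begin{proof}
By \eqref{beta}, \eqref{coef} and \eqref{dist},
$$H^0_\kappa(\Op(f))(0)\le\frac{4^a(\kappa-1)}{\sigma(\kappa-a-1)}\Big(\sum_r\sqrt{p_r}\frac{(\kappa)_r}{(\kappa-a)_r}\Big)\sup_we^{-ad(0,w)}f(w).$$
The factor in front of the supremum is bounded for large $\nu$, by \eqref{beta} and \eqref{moments}. By equivariance, $H^0_\kappa(\Op(f))(z)\le C\sup_we^{-ad(z,w)}f(w)$ for all $z$. It remains to use Berezin's inequality \cite{berezin}: for $Z\ge0$, Jensen's inequality and \eqref{trace} give $\Tr Z^\delta\le(\kappa-1)\int H^0_\kappa(Z)^\delta d\iota$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniform}]
Write $\theta=1+3\tau$ and $L'=e^aL$, with $L$ from Proposition \ref{maximal}. Take $\nu$ so large that both lemmas apply, $\epsilon_\nu\le1$ and $\epsilon_\nu L'\le\tau$. The function $H^k+\epsilon_\nu M$ is at most $CM$ everywhere. It is at most $(1+\tau)s$ where $H^k\le s$ and $M\le L's$. Hence
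$$H^k+\epsilon_\nu M\le(1+\tau)s+f_1+f_2,$$
where $f_1=CL's\one_{\{H^k>s\}}$ and $f_2=CM\one_{\{M>L's\}}$. Lemma \ref{domination} and Weyl's inequality give
\begin{align*}
N(\theta s,\T^\nu_{\mu,k}(A))&\le N(\tau s,\Op(f_1))+N(\tau s,\Op(f_2))\\
&\le(\tau s)^{-1}\Tr\Op(f_1)+(\tau s)^{-\delta}\Tr\big(\Op(f_2)^\delta\big).
\end{align*}
The first term is at most $C\nu\,m_k(s)$. For the second, suppose $f_2(w)\ne0$. Then $M\ge e^{-a}M(w)>Ls$ on $D_w$. Consequently, for all $z$ and $w$,
$$e^{-2d(z,w)}f_2(w)^\delta\le C\Lambda\big(M^\delta\one_{\{M>Ls\}}\big)(z).$$
By Lemma \ref{schatten} and Proposition \ref{maximal}, $\Tr(\Op(f_2)^\delta)\le C\nu s^\delta m_k(s)$.
\end{proof}

\section{The limit of the trace}\label{traces}

\begin{proof}[Proof of Theorem \ref{main}(a)]
We may assume $A\ne0$. Let $\rho$ be the image of $\iota$ under $H^k$, and let $\rho_\nu$ be $1/\nu$ times the counting measure of the positive eigenvalues of $\T^\nu_{\mu,k}(A)$. These measures live on $(0,\nm A]$. By Corollary \ref{weyl}, their restrictions to $(\epsilon,\infty)$ converge weakly for every $\epsilon>0$, and $\psi$ is continuous $\rho$-almost everywhere. Hence
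$$\lim_{\nu\to\infty}\int_{(\epsilon,\infty)}\psi\,d\rho_\nu=\int_{(\epsilon,\infty)}\psi\,d\rho.$$

Proposition \ref{uniform} says that $\rho_\nu((t,\infty))\le C\iota\{\theta H^k>t\}$ for all $t>0$ and $\nu\ge\nu_0$. The same bound for closed half-lines follows by taking limits. The layer cake formula for the nondecreasing function $\min(\Psi,\Psi(\epsilon))$ now gives
$$\int_{(0,\epsilon]}|\psi|\,d(\rho_\nu+\rho)\le(C+1)\int_\D\min\big(\Psi(\theta H^k),\Psi(\epsilon)\big)\,d\iota.$$
Since $H^k>0$ almost everywhere and $\iota(\D)=\infty$, condition \eqref{hyp} forces $\Psi(\epsilon)\to0$ as $\epsilon\to0$. The right side is independent of $\nu$ and tends to $0$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
First let $\psi$ be continuous and nondecreasing, with $\psi(0)=0$ and $\psi(2x)\le C\psi(x)$. If $\int\psi(H^k)\,d\iota<\infty$, then (a) applies with $\theta=2$. Otherwise apply (a) to $\psi\one_{[\epsilon,\infty)}$ and let $\epsilon\to0$. This shows that the left side of \eqref{limit} is infinite too. The powers $x^p$ are covered by this case.

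Now let $\Tr A=1$ and let $\psi$ be concave. The function $\psi_1(x)=\max_{[0,\min(x,1)]}\psi$ is nondecreasing and concave, so the first case applies to it. If $\psi_1\ne0$, then $\psi-\psi_1$ vanishes near $0$. If $\psi_1=0$, then $x\psi(1)\le\psi(x)\le0$. In both cases $|\psi-\psi_1|\le Cx$ on $[0,1]$. By \eqref{trace}, part (a) applies to $\psi-\psi_1$ extended by zero. For convex $\psi$, change sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Write $H=H^0_\mu$ and $\T^\nu=\T^\nu_{\mu,0}$. Let
$$A_0=e_1\otimes e_1^*,\qquad h=\max H(A_0),\qquad \beta_\nu=\nm{\T^\nu(A_0)}.$$
The operator $\T^\nu(A_0)$ is diagonal and annihilates $e_0$. By \eqref{symbol} and \eqref{coef}, each value of $H(A_0)$ is an average of its eigenvalues which gives positive weight to the eigenvalue $0$. Hence $\beta_\nu>h$.

We construct $A_1,A_2,\dots$ inductively, in the form
$$A_i=t_i\sum_{l=1}^{N_i}g_{z_{il}}A_0g_{z_{il}}^{-1},\qquad N_i=\lceil2^{-i}/t_i\rceil.$$
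Suppose that $A_1,\dots,A_{i-1}$ have been chosen. The Husimi function of their sum is $O((1-|z|^2)^\mu)$, so it exceeds $t$ on a set of measure $O(t^{-1/\mu})$. As $\mu>1$, we can choose $0<t_i\le4^{-i}$ so small that
\begin{equation}\label{ex1}
\iota\{H(A_1+\dots+A_{i-1})>ht_i/i\}\le2^{-i}N_i.
\end{equation}
For $i>1$ we also require $t_i\le t_{i-1}/(4i)$. We then choose the points $z_{il}$ so far apart that
\begin{equation}\label{ex2}
H(A_i)\le(1+1/i)ht_i,\qquad N\big((1-1/i)\beta_\nu t_i,\T^\nu(A_i)\big)\ge N_i\quad(\nu=1,\dots,i).
\end{equation}
The first condition can be met because $H(A_0)$ tends to $0$ at $\partial\D$. For the second, let $e_j$ be an eigenvector of $\T^\nu(A_0)$ for $\beta_\nu$. Then
$$\T^\nu(A_i)\ge t_i\beta_\nu\sum_l(g_{z_{il}}e_j)\otimes(g_{z_{il}}e_j)^*,$$
and the Gram matrix of the vectors $g_{z_{il}}e_j$ tends to the identity as the points separate.

The operator $A=\sum_{i\ge1}A_i$ is trace-class, since $\Tr A_i\le2^{1-i}$. Also $\sum_{i'>i}H(A_{i'})\le2h\sum_{i'>i}t_{i'}\le ht_i/i$. With \eqref{ex1} and \eqref{ex2} this gives
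$$\iota\{H(A)>(1+3/i)ht_i\}\le2^{-i}N_i.$$
Let $\chi_i$ be continuous and nondecreasing, equal to $0$ up to $(1+3/i)ht_i$ and to $1$ from $(1+4/i)ht_i$ on. The series $\psi=\sum_i\chi_i/N_i$ converges uniformly, and $\int\psi(H(A))\,d\iota\le\sum_i2^{-i}=1$.

On the other hand, fix an integer $\nu$. For all large $i$ we have $(1-1/i)\beta_\nu\ge(1+4/i)h$. Since $\T^\nu(A)\ge\T^\nu(A_i)$, \eqref{ex2} then gives $\Tr\chi_i(\T^\nu(A))\ge N_i$. Hence $\Tr\psi(\T^\nu(A))=\infty$. Finally, replace $A$ by $A/\Tr A$ and $\psi(x)$ by $\psi(x\Tr A)$.
\end{proof}

\section{Majorization}\label{majorization}

In this section $k=0$ and we write $\T^\nu_\mu=\T^\nu_{\mu,0}$. By equivariance, $P_0^*K_y^{\mu+\nu}=K^\mu_y\otimes K^\nu_y$. Thus $P_0(f\otimes h)=fh$, and the kernels $A(x,y)=\langle AK_y,K_x\rangle$ satisfy
\begin{equation}\label{kernel}
\T^\nu_\mu(A)(x,y)=(1-x\bar y)^{-\nu}A(x,y).
\end{equation}
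It follows that $\T^{\nu+1}_\mu=\T^1_{\mu+\nu}\T^\nu_\mu$. It also follows that the output of $e_0\otimes e_0^*$, and hence of any coherent state, has the eigenvalues $(\nu)_j/(\mu+\nu)_j$.

We begin with $B=\T^1_\mu(A)$. Let $A_N$ and $B_N$ be the upper left $N\times N$ corners of the matrices of $A$ and $B$, taken in the bases $(e_j)$ of $\Hc_\mu$ and $\Hc_{\mu+1}$. On $\C^N$, with basis $e_0,\dots,e_{N-1}$ and the convention $e_N=0$, define
$$Xe_j=x_je_j,\qquad Ye_j=y_je_{j+1},\qquad x_j=\sqrt{\frac{\mu+j}\mu},\qquad y_j=\sqrt{\frac{j+1}\mu}.$$
These are the corners of the matrices of multiplication by $1$ and by $z$ from $\Hc_{\mu+1}$ to $\Hc_\mu$. Comparing coefficients in $A(x,y)=(1-x\bar y)B(x,y)$ gives
\begin{equation}\label{inverse}
A_N=XB_NX^*-YB_NY^*.
\end{equation}
With $c=(\mu-1)/\mu>0$ we have
\begin{equation}\label{relations}
XX^*-YY^*=I,\qquad x_j^2-y_j^2=c.
\end{equation}
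The following lemma is the key to Theorem \ref{major}.

\begin{lemma}\label{degree}
Let $V\subset\C^N$ be a subspace of dimension $n$, where $1\le n<N$. There is an orthogonal projection $Q$ of rank $n$ such that $R=X^*QX-Y^*QY$ leaves $V$ invariant, $R\ge c$ on $V$, and $R\le0$ on $V^\perp$.
\end{lemma}

\begin{proof}
For $\alpha,\beta\in\C$ we have
$$|x_j\alpha-y_j\beta|^2-|y_j\alpha-x_j\beta|^2=c(|\alpha|^2-|\beta|^2).$$
Hence, for $f,h\in\C^N$ and with $h_N=0$,
$$\nm{X^*f-Y^*h}^2=\sum_{j<N}|x_jf_j-y_jh_{j+1}|^2\ge c(\nm f^2-\nm h^2).$$
Let $Q$ be any orthogonal projection of rank $n$. Taking $f=QXv$ and $h=QYv$, we get $\nm{Rv}^2\ge c\langle Rv,v\rangle$ for all $v$. So $R$ has no eigenvalue in $(0,c)$.

Identify $Q$ with its range, a point of the Grassmannian $\mathrm{Gr}$ of $n$-planes in $\C^N$. This is a compact, connected, oriented manifold without boundary. Because of the gap, the number of positive eigenvalues of $R$ is constant on $\mathrm{Gr}$. For the span of $e_0,\dots,e_{n-1}$ we find
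$$R=\mathrm{diag}(c,\dots,c,x_{n-1}^2,0,\dots,0),$$
with $n$ positive entries. Thus for every $Q$, the matrix $R$ has $n$ eigenvalues in $[c,\infty)$ and $N-n$ eigenvalues in $(-\infty,0]$.

The same is true of $R_t=X^*QX-tY^*QY$ for $0\le t\le1$, because $R\le R_t\le R_0$ and $R_0$ has rank $n$. Let $\Phi_t(Q)\in\mathrm{Gr}$ be the spectral subspace of $R_t$ for $[c,\infty)$. By the gap, it depends continuously on $(t,Q)$. The map $\Phi_0$ sends a subspace $W$ to $X^*W$, so it is a diffeomorphism of $\mathrm{Gr}$. Hence $\Phi_1$ has nonzero degree and is surjective. Any $Q$ with $\Phi_1(Q)=V$ has the required properties.
\end{proof}

\begin{proposition}\label{onestep}
Let $A\ge0$ be compact and $B=\T^1_\mu(A)$. Then for every $n\ge1$
\begin{equation}\label{comparison}
(\mu-1)S_n(B)+n\lambda_{n-1}(B)\le\mu S_n(A).
\end{equation}
If $A=A^\downarrow$, then $B=B^\downarrow$ and equality holds.
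\end{proposition}

\begin{proof}
Let $N>n$ and $b=\lambda_{n-1}(B_N)$. Let $V$ be spanned by orthonormal eigenvectors for the $n$ largest eigenvalues of $B_N$, and take $Q$ and $R$ from Lemma \ref{degree}. By \eqref{relations} we have $\Tr R=n$. Hence, by \eqref{inverse},
$$S_n(A)\ge\Tr(QA_N)=\Tr(RB_N)=nb+\Tr\big(R(B_N-b)\big).$$
Both $R$ and $B_N-b$ preserve $V$ and $V^\perp$. On $V^\perp$ both are negative semidefinite, so their product has nonnegative trace there. On $V$ we have $R\ge c$ and $B_N-b\ge0$. Therefore
$$S_n(A)\ge nb+c\big(S_n(B_N)-nb\big)=cS_n(B_N)+\frac n\mu\lambda_{n-1}(B_N).$$
Since $B$ is compact, $B_N\to B$ in norm, and \eqref{comparison} follows.

If $A=\mathrm{diag}(a_j)$ with $a_j$ nonincreasing, then $B=\mathrm{diag}(b_j)$ by \eqref{kernel}, and \eqref{inverse} reads
$$(\mu+j)b_j=\mu a_j+jb_{j-1}.$$
So $b_0=a_0$, and by induction $a_j\le b_j\le b_{j-1}$. Summing the recursion over $j<n$ gives equality in \eqref{comparison}.
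\end{proof}

\begin{proof}[Proof of Theorem \ref{major}(b)]
Let $A$ and $D$ be positive compact operators with $D=D^\downarrow$ and $S_n(A)\le S_n(D)$ for all $n$. Put $B=\T^1_\mu(A)$ and $E=\T^1_\mu(D)$. By Proposition \ref{onestep}, $E=E^\downarrow$ and
\begin{align*}
(\mu+n-1)S_n(B)&\le\mu S_n(D)+nS_{n-1}(B),\\
(\mu+n-1)S_n(E)&=\mu S_n(D)+nS_{n-1}(E).
\end{align*}
Induction on $n$, starting from $S_0=0$, gives $S_n(B)\le S_n(E)$. Thus the pair $(B,E)$ satisfies the hypotheses made on $(A,D)$, with weight $\mu+1$. Iterating, we obtain
\begin{equation}\label{iterate}
S_n(\T^\nu_\mu(A))\le S_n(\T^\nu_\mu(D)),\qquad\nu=1,2,\dots
\end{equation}
Now take $D=A^\downarrow$.
\end{proof}

The choice $D=e_0\otimes e_0^*$ in \eqref{iterate} already proves the conjecture of Lieb and Solovej. To reach real $\nu$ we first pass to the limit, in the way used in \cite{abreu1,abreu2,depalma} for the plane and the sphere.

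Let $\Omega^\#$ be the disk about $0$ with the same $\iota$-measure as $\Omega$. For $0\le f\in L^1(\iota)$, let $f^\#$ be its radial nonincreasing rearrangement with respect to $\iota$, and let
$$T_f=(\mu-1)\int_\D f(z)\,(g_ze_0)\otimes(g_ze_0)^*d\iota(z)$$
be its Toeplitz operator on $\Hc_\mu$.

\begin{corollary}\label{kyfan}
Let $A\ge0$ be compact and $0\le f\in L^1(\iota)$. Then
\begin{equation}\label{rearr}
\int_\D fH^0_\mu(A)\,d\iota\le\int_\D f^\#H^0_\mu(A^\downarrow)\,d\iota.
\end{equation}
Consequently $S_n(T_f)\le S_n(T_{f^\#})$ for all $n$.
\end{corollary}

\begin{proof}
Assume $A\ne0$, and put $u=H^0_\mu(A)$ and $u^\downarrow=H^0_\mu(A^\downarrow)$. For $t>0$ and compact $B\ge0$,
\begin{equation}\label{hinge}
\Tr(B-t)_+=\max_{n\ge0}\,(S_n(B)-nt).
\end{equation}
Hence Theorem \ref{major}(b) and Theorem \ref{main}(a) give $\int(u-t)_+d\iota\le\int(u^\downarrow-t)_+d\iota$.

The positive function $u^\downarrow$ is a combination, with coefficients $\lambda_{n-1}(A)-\lambda_n(A)\ge0$, of the functions $(1-x)^\mu\sum_{j<n}\frac{(\mu)_j}{j!}x^j$, where $x=|z|^2$. Their derivatives in $x$ are $-\frac{(\mu)_n}{(n-1)!}x^{n-1}(1-x)^{\mu-1}$, so $u^\downarrow$ is radial and nonincreasing. Let $0<\iota(\Omega)<\infty$, and let $t$ be the value of $u^\downarrow$ on $\partial\Omega^\#$. Then
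$$\int_\Omega u\,d\iota\le t\,\iota(\Omega)+\int_\D(u-t)_+d\iota\le t\,\iota(\Omega)+\int_\D(u^\downarrow-t)_+d\iota=\int_{\Omega^\#}u^\downarrow d\iota.$$
Integrating over the level sets of $f$ gives \eqref{rearr}. For a projection $A=Q$ of rank $n$, this says $\Tr(QT_f)\le\Tr(Q^\downarrow T_{f^\#})$, and Ky Fan's principle gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{major}(a)]
For $\nu=1$ the inequality is contained in \eqref{iterate}, so let $\nu>1$. As $S_n$ is convex and continuous, we may assume $A=f\otimes f^*$ with $\nm f=1$. Then $\T^\nu_\mu(A)=M_fM_f^*$, where $M_f\colon\Hc_\nu\to\Hc_{\mu+\nu}$ is multiplication by $f$. This operator has the same nonzero eigenvalues as $M_f^*M_f$.

Let $Q$ be a projection of rank $n$ on $\Hc_\nu$, and let $u=H^0_\mu(A)=|f|^2(1-|z|^2)^\mu$. By \eqref{rearr} on $\Hc_\nu$,
$$\frac{\Tr(QM_f^*M_f)}{\mu+\nu-1}=\int_\D uH^0_\nu(Q)\,d\iota\le\int_\D u^\#H^0_\nu(Q^\downarrow)\,d\iota.$$
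The integral of $u^\#$ over a disk about $0$ equals the integral of $u$ over some set of the same measure. By \eqref{rearr} on $\Hc_\mu$, it is therefore at most the integral of $(1-|z|^2)^\mu$ over that disk. Since $H^0_\nu(Q^\downarrow)$ is radial and nonincreasing, we conclude that
$$\Tr(QM_f^*M_f)\le(\mu+\nu-1)\int_\D(1-|z|^2)^\mu H^0_\nu(Q^\downarrow)\,d\iota=\sum_{j<n}\frac{(\nu)_j}{(\mu+\nu)_j}.$$
Maximizing over $Q$ proves the inequality.

Now let $\nu\ge1$ and let $A\ge0$ be any operator of trace one. Let $B$ be its output and $B_0$ the output of a coherent state. These have equal traces. By \eqref{hinge}, for all $t>0$,
$$\Tr(B-t)_+\le\Tr(B_0-t)_+,\qquad\Tr\min(B,t)\ge\Tr\min(B_0,t).$$
In terms of the positive measure $\omega=-\psi''$, a concave $\psi$ as in the theorem can be written
$$\psi(x)=\psi'_+(\tfrac12)\,x+\int_{(0,1/2]}\min(x,t)\,d\omega(t)-\int_{(1/2,1)}(x-t)_+\,d\omega(t).$$
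Thus $\Tr\psi(B)\ge\Tr\psi(B_0)$. If $\nm B<1$, then $\Tr(B-t)_+=0<\Tr(B_0-t)_+$ for $\nm B<t<1$. In that case the inequality is strict whenever $\psi$ is strictly concave and $\Tr\psi(B_0)$ is finite.

It remains to show that $\nm B=1$ forces $A$ to be coherent. In this case $\nm A=1$, so $A=f\otimes f^*$. A unit vector $h$ with $Bh=h$ satisfies $P_0^*h=f\otimes f_1$ for some unit vector $f_1$. Taking adjoints in $P_0(M_z\otimes I)=P_0(I\otimes M_z)$, where $M_z$ is multiplication by $z$ on each factor, we get
$$M_z^*f\otimes f_1=f\otimes M_z^*f_1.$$
So $M_z^*f=\bar yf$ for some $y\in\C$, and $\langle f,z^j\rangle=\bar y^j\langle f,1\rangle$ for all $j$. As $f\in\Hc_\mu$ is nonzero, it follows that $|y|<1$ and that $f$ is a multiple of $K^\mu_y$.
\end{proof}

Two questions remain. Our proof of Theorem \ref{major}(b) moves in steps of one, and we do not know whether that statement holds for non-integer $\nu$. We also have not determined the minimizers of the output entropy for $k\ge1$. The computations for $SU(2)$ in \cite{ARS} suggest that they need not be coherent states.

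\end{document}
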